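\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\AQ}{\mathcal{A}_Q}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\vep}{\varepsilon}
\newcommand{\pt}[1]{[\![#1]\!]}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Heat flow for multiple-valued functions and maps into polyhedra]{On the existence and H\"older regularity of the heat flow for multiple-valued functions and maps into polyhedra}
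\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a heat flow for Almgren's $Q$-valued functions which is H\"older continuous at all interior points and positive times, for arbitrary data of finite energy, in every dimension and codimension. We also extend the Chen--Struwe theorem on partially regular harmonic map flows to a class of singular targets without curvature bounds, which contains all finite Euclidean polyhedra. Both results follow from parabolic H\"older estimates, \emph{uniform} in $\vep$, for constrained minimizers of
\[
\EE_\vep(v)=\int_0^\infty\frac{e^{-t/\vep}}{\vep}\int_M\big(\vep|\partial_tv|^2+|\nabla v|^2\big)\,dx\,dt .
\]
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the gradient flow of the Dirichlet energy among maps with values in a \emph{singular} closed set $X\subset\RR^N$. Formally, it reads
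\begin{equation}\label{eq:flow}
\begin{cases}
u\in X,\quad \partial_tu-\Delta u\perp X&\text{in }M\times(0,\infty),\\
u=u_0&\text{on }(M\times\{0\})\cup(\partial M\times(0,\infty)),
\end{cases}
\end{equation}
where $(M,g)$ is a smooth compact Riemannian manifold of dimension $n\ge2$, whose boundary may be empty. The main example is Almgren's space $\AQ(\RR^p)$ of unordered $Q$-tuples of points of $\RR^p$, which can be realized as a polyhedral cone.

If $X$ is a smooth closed manifold, Chen and Struwe \cite{CS} proved that \eqref{eq:flow} has a global weak solution which is regular outside a closed set of parabolic codimension two. For singular targets, the theory has been developed under an \emph{upper} curvature bound. Mayer \cite{May} constructed the flow into CAT(0) spaces, and its Lipschitz regularity was recently proved by Lin, Segatti, Sire and Wang \cite{LSSW} and by Zhang and Zhu \cite{ZZ}; see also \cite{HZZ,LW}. These works rest on the convexity of the squared distance from \emph{every} point of the target. This property fails, at all scales, near a vertex of the surface of a cube, and near a multiple point of $\AQ(\RR^p)$ when $p\ge2$.

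For such targets much more is known in the elliptic case. Minimizing $Q$-valued functions are H\"older continuous by Almgren's theorem \cite{Alm,DS}. The continuity of stationary ones was proved for $n=2$ in \cite{LinCC,HS}, and in higher dimensions only very recently \cite{Dir}. On the parabolic side, Zhu \cite{Zhu} obtained by time discretization an energy reducing $Q$-valued flow which is H\"older continuous as a curve in $L^2$. To our knowledge, it has remained open whether general data generate a \emph{continuous} $Q$-valued heat flow, and whether the Chen--Struwe theorem holds for polyhedra which have no upper curvature bound. We answer both questions affirmatively.

We follow the strategy introduced by Audrito \cite{Aud} for a scalar Cauchy--Neumann problem. One minimizes a Weighted Energy-Dissipation functional, in our case
\begin{equation}\label{eq:WED}
\EE_\vep(v)=\int_0^\infty\frac{e^{-t/\vep}}{\vep}\int_M e_\vep(v)\,dx\,dt,\qquad e_\vep(v):=\vep|\partial_tv|^2+|\nabla v|^2,
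\end{equation}
and proves that the minimizers, which solve an elliptic problem in space-time, obey parabolic H\"older bounds independent of $\vep$. Existence and regularity are then obtained together as $\vep\to0$. Functionals of this kind go back to Ilmanen \cite{Ilm}. They were studied in metric spaces in \cite{RSSS} and applied to CAT(0) targets in \cite{LSSW}.

In \cite{Aud} the decay of the oscillation comes from De Giorgi's truncation method. This cannot suffice here, since $Q$-valued maps which are critical only for variations in the target may be discontinuous \cite{HS}. We use variations in the domain as well. They give versions of the monotonicity formulas of Struwe \cite{Str} and Almgren--Poon \cite{Poo} which hold at fixed $\vep$ and at all scales, across the transition from the parabolic regime $r>\sqrt\vep$ to the elliptic regime $r<\sqrt\vep$.

The oscillation decay is then proved by induction on the strata of $X$. At a scale where the energy is small there are two possibilities. Either the map is close to one point of the stratum under consideration, or its frequency about every nearby point of that stratum is small. In the second case the frequency stays small at all lower scales. We show that this keeps the map away from the stratum, so that the inductive hypothesis applies.

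Frequency functions were used for singular targets in \cite{Alm,Lin,GS}, for uniform bounds in singularly perturbed systems in \cite{CL,NTTV}, and for limits of minimizers of \eqref{eq:WED} with CAT(0) targets in \cite{LSSW}. The last paper also observes that Struwe's formula needs no curvature assumption. We borrow the penalization from \cite{CS} and the idea of point selection from \cite{Sch}.

\subsection{Functional setting}
A vector field $\zeta$ defined on an open set $U\subset\RR^N$ is \emph{inward} if $\dist(y+h\zeta(y),X)=o(h)$ as $h\to0^+$, for every $y\in X\cap U$.

\begin{defn}\label{def:adm}
A nonempty closed set $X\subset\RR^N$ is \emph{admissible} if there are $c_0>0$ and closed sets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_m=X$ with the following property. Set
\[
\varrho_k(y):=\min\{1,\dist(y,X_{k-1})\},\qquad 0\le k\le m+1,
\]
where $\dist(y,\emptyset)=\infty$. For every $q\in X_k\setminus X_{k-1}$ there is a Lipschitz vector field $\xi_q$ on the ball $B(q,c_0\varrho_k(q))$ such that $-\xi_q$ is inward and
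\begin{equation}\label{eq:xi}
(\xi_q(y)-\xi_q(y'))\cdot(y-y')\ge|y-y'|^2,\qquad |\xi_q(y)-(y-q)|\le\frac{|y-q|^2}{c_0\varrho_k(q)} .
\end{equation}
\end{defn}

Thus $X$ is almost star-shaped about $q$, up to a radius comparable with the distance from the lower strata. We check in Appendix \ref{app} that the following sets are admissible:
\begin{itemize}
\item every finite union of closed convex polyhedra, bounded or not;
\item the image of a compact such union under a smooth diffeomorphism of $\RR^N$;
\item every compact smooth submanifold, possibly with boundary or corners;
\item every cone over a closed smooth submanifold of the unit sphere.
\end{itemize}
Abstract finite Euclidean simplicial complexes are covered too, since they admit piecewise linear length preserving embeddings \cite{Min}.

We fix $u_0\in H^1(M;\RR^N)$ with $u_0\in X$ a.e., and set $E_0:=\int_M|\nabla u_0|^2$. The space $\UU_0$ consists of the maps which belong to $H^1(M\times(0,T);\RR^N)$ for all $T$ and have the traces prescribed in \eqref{eq:flow}. We write $\UU_0(X)$ for those with values in $X$ a.e.

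Let $M_\infty:=(M\setminus\partial M)\times(0,\infty)$. For $z=(x,t)$ we use the parabolic distance $\|z-z'\|:=\max\{d(x,x'),|t-t'|^{1/2}\}$, with balls $\PP_R(z):=B_R(x)\times(t-R^2,t+R^2)$. We call $\PP_R(z)$ \emph{interior} if $R^2<t$, $4R<d(x,\partial M)$ and $R\le R_0$. Here $R_0=R_0(M)\le1$ is chosen so that, on such balls $B_R(x)$, the sectional curvatures are bounded in absolute value by $R^{-2}$ and the injectivity radius is at least $2R$.

\subsection{Main results}
We first state the uniform estimate.

\begin{thm}\label{thm:main}
Let $X$ be admissible. There are $\alpha,\delta_0\in(0,1)$ and $C>0$, depending only on $n$ and $X$, and for every $\vep\in(0,1]$ a minimizer $u_\vep$ of $\EE_\vep$ in $\UU_0(X)$, with the following property. Let $\PP_R(z_0)$ be interior, $R^2\ge\vep$, and $\Theta:=R^{-n}\int_{\PP_R(z_0)}e_\vep(u_\vep)$. If $\Theta<\delta_0$, then
\begin{equation}\label{eq:main1}
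|u_\vep(z)-u_\vep(z')|\le C\big(\|z-z'\|/R\big)^\alpha\qquad\text{for }z,z'\in\PP_{R/4}(z_0).
\end{equation}
If $X$ is a cone with vertex $0$, then, with no restriction on $\Theta$,
\begin{equation}\label{eq:main2}
|u_\vep(z)-u_\vep(z')|\le C\,\Theta^{1/2}\big(\|z-z'\|/R\big)^\alpha\qquad\text{for }z,z'\in\PP_{R/4}(z_0).
\end{equation}
In all cases $\Theta\le3E_0R^{2-n}$.
\end{thm}

To describe the limit we need a notion of solution.

\begin{defn}\label{def:weak}
A map $u\in\UU_0(X)$ is a \emph{weak solution} to \eqref{eq:flow} if
\begin{equation}\label{eq:weak}
\int \eta\,\partial_tu\cdot\zeta(u)+\nabla u:\nabla\big(\eta\,\zeta(u)\big)\ge0
\end{equation}
for every bounded Lipschitz inward field $\zeta$ on $\RR^N$ and every $0\le\eta\in C_0^\infty(M_\infty)$. It is \emph{stationary} in an open set $U\subset M_\infty$ if
\begin{gather}
\int|\nabla u|^2\dv Y-2(\nabla u\otimes\nabla u):\nabla Y=2\int\partial_tu\cdot\partial_Yu,\label{eq:stat}\\
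2\int\eta|\partial_tu|^2\le\int|\nabla u|^2\partial_t\eta-2\,\partial_tu\cdot\partial_{\nabla\eta}u,\label{eq:locen}
\end{gather}
for all smooth vector fields $Y$ tangent to $M$ and all smooth $\eta\ge0$, with compact support in $U$.
\end{defn}

For a closed smooth manifold $X$, \eqref{eq:weak} is the usual weak formulation.

\begin{cor}\label{cor:flow}
Let $X$ be admissible. Along a sequence $\vep_j\to0$, the maps $u_{\vep_j}$ converge weakly in $H^1(M\times(0,T))$, for every $T$, to a weak solution $u$ of \eqref{eq:flow} satisfying
\begin{equation}\label{eq:energy}
\int_M|\nabla u(t)|^2+2\int_0^t\!\!\int_M|\partial_tu|^2\le E_0\qquad\text{for every }t>0.
\end{equation}
There is a relatively closed set $\Sigma\subset M_\infty$ such that:
\begin{enumerate}
\item[(i)] in $M_\infty\setminus\Sigma$, the map $u$ is stationary and of class $C^{\alpha,\alpha/2}_{loc}$, $u_{\vep_j}\to u$ locally uniformly, and $\nabla u_{\vep_j}\to\nabla u$ in $L^2_{loc}$;
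\item[(ii)] $\Sigma$ has locally finite $n$-dimensional parabolic Hausdorff measure, and each time slice satisfies $\mathcal H^{n-2}(\Sigma_t)\le C(n,X)E_0$;
\item[(iii)] if $X$ is a cone, then $\Sigma=\emptyset$.
\end{enumerate}
\end{cor}

For $Q$-valued functions $u=\sum_i\pt{u_i}$ we use the notation of \cite{DS}. In particular, products of derivatives of $u$ are summed over the sheets.

\begin{cor}\label{cor:Q}
For every $u_0\in W^{1,2}(M;\AQ(\RR^p))$ there is a map $u$, in $W^{1,2}(M\times(0,T);\AQ(\RR^p))$ for all $T$, with initial and boundary values $u_0$, such that
\[
u\in C^{\alpha,\alpha/2}_{loc}(M_\infty;\AQ(\RR^p)),\qquad\alpha=\alpha(n,p,Q)>0.
\]
It satisfies \eqref{eq:stat} and \eqref{eq:locen} in $M_\infty$, the inequality \eqref{eq:energy}, and
\begin{equation}\label{eq:Qouter}
\int\sum_{i=1}^Q\Big(\partial_tu_i\cdot\psi(z,u_i)+\nabla u_i:\nabla\big[\psi(z,u_i)\big]\Big)=0\qquad\text{for all }\psi\in C_0^\infty(M_\infty\times\RR^p;\RR^p).
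\end{equation}
Near each point of a dense open set, $u$ is a superposition of $Q$ smooth solutions of the heat equation.
\end{cor}

In contrast with the CAT(0) case, H\"older continuity cannot be improved to Lipschitz continuity. The map $u_0(x)=\sum_{y^Q=x}\pt{y}$ minimizes the Dirichlet energy in the unit disc of $\mathbb C$ \cite{Alm}. Hence the constant path is the only minimizer of $\EE_\vep$, and $\alpha(2,2,Q)\le1/Q$. We stress that our statements concern the solutions constructed here. We claim neither uniqueness nor the regularity of all weak solutions.

\subsection{Structure of the paper}
Section \ref{sec:global} contains the construction of $u_\vep$ and the variational identities. The monotonicity formula is proved in Section \ref{sec:mono}. The induction on the strata, which is the core of the argument, occupies Section \ref{sec:holder}. We pass to the limit in Section \ref{sec:proofs} and verify the examples in Appendix \ref{app}.

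\section{Global uniform energy estimates}\label{sec:global}
We obtain $u_\vep$ as a limit of unconstrained minimizers, which have the advantage of being $C^1$. For $\Lambda>0$, let $\EE_{\vep,\Lambda}$ be the functional \eqref{eq:WED} with $e_\vep(v)$ replaced by $e_\vep(v)+\Lambda\dist^2(v,X)$.

\begin{prop}\label{prop:global}
For every $\vep\in(0,1]$ there are minimizers $u_{\vep,\Lambda}$ of $\EE_{\vep,\Lambda}$ in $\UU_0$ and a minimizer $u_\vep$ of $\EE_\vep$ in $\UU_0(X)$ such that, along a sequence $\Lambda\to\infty$ and for every $T$,
\begin{equation}\label{eq:Lconv}
u_{\vep,\Lambda}\to u_\vep\ \text{ in }H^1(M\times(0,T)),\qquad\Lambda\dist^2(u_{\vep,\Lambda},X)\to0\ \text{ in }L^1(M\times(0,T)).
\end{equation}
Set $I(t):=\int_M|\partial_tu_\vep|^2$ and $P(t):=\int_M|\nabla u_\vep|^2$. Then, for a.e.\ $t$ and every interval $J\subset(0,\infty)$,
\begin{equation}\label{eq:global}
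2\int_0^\infty I\le E_0,\qquad P(t)+2\int_0^tI\le E_0+\vep I(t),\qquad\int_J\int_Me_\vep(u_\vep)\le E_0(|J|+\vep).
\end{equation}
\end{prop}

\subsection{Basic properties of minimizers}
To allow for changes of scale we introduce two parameters $a,b>0$; the original problem has $(a,b)=(1,\vep)$. We write $D$ for the gradient and the covariant derivative of the product metric $\hat g:=g+b^{-1}dt^2$, and set
\[
\LL:=\Delta+b\partial_t^2-a\partial_t,\qquad\LL^*:=\Delta+b\partial_t^2+a\partial_t,\qquad e:=|Du|^2+\Lambda\dist^2(u,X),
\]
so that $|Du|^2=|\nabla u|^2+b|\partial_tu|^2$. The tensor $S(Y,Y'):=\partial_Yu\cdot\partial_{Y'}u$ is nonnegative and has trace $|Du|^2$. A \emph{local minimizer} is an $H^1$ map which minimizes $\int\exp(-at/b)\,e\,dx\,dt$ under compactly supported perturbations.

\begin{lem}\label{lem:var}
Let $u$ be a local minimizer. Then $u\in C^1$, $|\LL u|\le\Lambda\dist(u,X)$, and
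\begin{equation}\label{eq:inner}
\int e\dv Y-2S:DY=2a\int S(\partial_t,Y)
\end{equation}
for every smooth compactly supported space-time vector field $Y$. If $q\in X_k\setminus X_{k-1}$, $0\le\eta\in C_0^\infty$ and $|u-q|<c_0\varrho_k(q)/2$ on $\supp\eta$, then
\begin{equation}\label{eq:outer}
\int\eta\,e\le-\int\xi_q(u)\cdot\partial_{D\eta+a\eta\partial_t}u .
\end{equation}
\end{lem}

\begin{proof}
Since $\dist(\cdot,X)$ is $1$-Lipschitz, the competitors $u\pm h\varphi$ give the bound on $\LL u$. As $\dist(u,X)\le C(1+|u|)$, elliptic regularity yields $u\in W^{2,r}_{loc}$ for all finite $r$.

Next, compose $u$ with the flow of $\tilde Y:=\exp(at/b)Y$ and change variables. Only the weight and the metric then depend on the parameter, and differentiation gives
\[
\int\exp(-at/b)\Big[e\Big(\dv\tilde Y-\tfrac ab\,dt(\tilde Y)\Big)-2S:D\tilde Y\Big]=0 .
\]
Since $D(at/b)=a\partial_t$, this is \eqref{eq:inner}.

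Finally, let $\tilde\eta:=\exp(at/b)\eta$ and $v_h:=u-h\tilde\eta\,\xi_q(u)$, $h>0$. At a point of $\supp\eta$, let $y\in X$ be nearest to $u$. Then $|y-q|\le2|u-q|$, so $\xi_q(y)$ is defined, and
\[
\dist(v_h,X)\le\big|u-y-h\tilde\eta\,(\xi_q(u)-\xi_q(y))\big|+o(h).
\]
By \eqref{eq:xi}, the upper right derivative of $\dist^2(v_h,X)$ at $h=0$ is at most $-2\tilde\eta\dist^2(u,X)$. The difference quotients are bounded. By \eqref{eq:xi} again, $Du:D(\xi_q(u))\ge|Du|^2$ a.e. Minimality and Fatou's lemma now give \eqref{eq:outer}.
\end{proof}

\begin{lem}\label{lem:constr}
A minimizer $u$ of $\EE_\vep$ in $\UU_0(X)$ satisfies \eqref{eq:inner} with $(a,b)=(1,\vep)$ and $e=e_\vep(u)$. Moreover,
\begin{equation}\label{eq:constr}
\int\vep\,\partial_tu\cdot\partial_t(\eta\zeta(u))+\eta\,\partial_tu\cdot\zeta(u)+\nabla u:\nabla(\eta\zeta(u))\ge0
\end{equation}
for every bounded Lipschitz inward field $\zeta$ on $\RR^N$ and every $0\le\eta\in H^1\cap L^\infty$ with compact support in $M_\infty$.
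\end{lem}

\begin{proof}
The proof of \eqref{eq:inner} preserves the constraint. The forward flow $\Phi_h$ of a Lipschitz inward field preserves the closed set $X$ \cite{Bre}. So, for smooth $\eta$ and $\tilde\eta=e^{t/\vep}\eta$, the maps $v_h:=\Phi_{h\tilde\eta}(u)$, $h>0$, are competitors. The quotients $(v_h-u)/h=\tilde\eta\int_0^1\zeta(\Phi_{\sigma h\tilde\eta}(u))\,d\sigma$ are bounded in $H^1$ and converge weakly to $\tilde\eta\zeta(u)$. Since $\EE_\vep$ is quadratic, \eqref{eq:constr} follows. General $\eta$ are obtained by mollification.
\end{proof}

\subsection{Proof of Proposition \ref{prop:global}}
The constant path $u_0$ has energy $E_0$, and the direct method gives $u_{\vep,\Lambda}$ with $\EE_{\vep,\Lambda}(u_{\vep,\Lambda})\le\inf_{\UU_0(X)}\EE_\vep\le E_0$. A weak limit $u_\vep$ as $\Lambda\to\infty$ lies in $\UU_0(X)$. By lower semicontinuity it is a minimizer, $\EE_\vep(u_{\vep,\Lambda})\to\EE_\vep(u_\vep)$, and the penalty term tends to zero. This proves \eqref{eq:Lconv}.

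For \eqref{eq:global} we use the argument of Serra and Tilli \cite{ST}, as in \cite[Section 2]{Aud}. Let
\[
G(t):=\vep^{-1}\int_t^\infty e^{(t-s)/\vep}(\vep I+P)(s)\,ds .
\]
Given $\eta\in C_0^\infty(0,\infty)$, set $\varphi(t):=t+h\int_0^t\eta$. The competitor $u_\vep(x,\varphi^{-1}(t))$ has energy $\vep^{-1}\int e^{-\varphi/\vep}(\vep I/\varphi'+P\varphi')$. Differentiating at $h=0$ and using Fubini's theorem, we get $\int e^{-t/\vep}\eta\,(P-\vep I-G)=0$. Thus $G=P-\vep I$ a.e., and $G'=(G-\vep I-P)/\vep=-2I$. Since $G\ge0$ and $G(0)\le E_0$, the three bounds follow. \qed

\section{Uniform monotonicity estimates}\label{sec:mono}
The cylinders adapted to $\LL$ are
\[
\CC_r(z):=B_r(x)\times(t-\ell(r),t+\ell(r)),\qquad\ell(r):=\max\{ar^2,r\sqrt b\}.
\]
The inverse of $\ell$ is concave, so these are the balls of a distance $\hat d$. For $\sigma\ge1$ we have $\sigma\ell(r)\le\ell(\sigma r)\le\sigma^2\ell(r)$. We set
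\[
\theta(z,r):=\frac{r^{2-n}}{\ell(r)}\int_{\CC_r(z)}e,\qquad\omega(z,r):=\osc_{\CC_r(z)}u+\theta(z,r)^{1/2},
\]
where $\osc$ is the diameter of the image.

Dividing lengths by $R$ and times by $\ell(R)$ replaces $(a,b,\Lambda)$ by $(aR^2/\ell(R),bR^2/\ell(R)^2,\Lambda R^2)$. This preserves local minimality, $\theta$ and $\omega$. We can therefore turn any $\CC_R(z)$ into a \emph{normalized} cylinder
\[
\CC_1=B_1\times(-1,1),\qquad\max\{a,b\}=1,
\]
whose centre we call $0$. In Sections \ref{sec:mono} and \ref{sec:holder} we only consider cylinders such that, after normalization, $|\mathrm{sec}|\le1$ and the injectivity radius is at least $2$ at all points of $B_1$. \emph{All constants are independent of $a$, $b$, $\Lambda$ and $g$.} In this section, unless otherwise indicated, they depend only on $n$.

\begin{prop}\label{prop:morrey}
If $u$ is a local minimizer in $\CC_R(z)$, then $\theta(z',r)\le C\theta(z,R)$ for all $z'\in\CC_{R/2}(z)$ and $r\le R/2$.
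\end{prop}

We work in a normalized cylinder. Fix a smooth cut-off $\chi=\chi_1(x)\chi_2(t)\in[0,1]$, compactly supported in $\CC_1$, equal to $1$ on $B_{7/8}\times(-\frac78,\frac78)$, and with $\|\chi\|_{C^2}\le C$. Let $\gamma_v(t):=(4\pi v)^{-1/2}\exp(-t^2/4v)$. For $z=(x_0,t_0)\in\CC_{1/2}$ and $0<s\le\frac18$, we write $d=d(x,x_0)$ and define
\[
\Gamma:=(4\pi s)^{-n/2}e^{-d^2/4s}\,\gamma_{bs}(t-t_0+as),\qquad w=w_{z,s}:=\chi^2\Gamma,\qquad\tilde\gamma:=\gamma_{2bs}(t-t_0+as).
\]
Unmarked integrals are taken over $\CC_1$.

\begin{lem}\label{lem:kernel}
The weights $w$ have the following properties.
\begin{enumerate}
\item[(i)] Let $\beta:=C(d^2/s)w+C\tilde\gamma$, with $C$ large. Then $|(\partial_s-\LL^*)w|\le\beta$, and $wD^2\log w\ge-(\frac w{2s}+\beta)\hat g$ where $w>0$. Moreover $\int\beta\le C$ and $\beta\le C|\log s|w+C\tilde\gamma$.
\item[(ii)] $\int_0^{1/8}\tilde\gamma\,ds\le1$ for every $t$.
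\item[(iii)] $\int w\to1$ as $s\to0$, uniformly. For every $K>0$,
\[
\int w\exp\Big(K\frac d{\sqrt s}+K\frac{|t-t_0|}{\ell(\sqrt s)}\Big)\le C(n,K).
\]
In particular, for $\sigma\ge1$ the mass of $w$ outside $\CC_{\sigma\sqrt s}(z)$ is at most $Ce^{-\sigma}$.
\item[(iv)] For $s_0\le\frac1{16}$ and $\eta>0$ there is $r_1=r_1(n,s_0,\eta)\in(0,\frac14)$ such that, for each $z\in\CC_{r_1}$, some $s(z)\in[s_0/2,2s_0]$ satisfies $\|w_{z,s(z)}-w_{0,s_0}\|_{L^1}\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Hessian comparison gives $|\nabla^2d^2-2g|\le Cd^2$. The time factor of $\Gamma$ solves $\partial_s\gamma=(b\partial_t^2+a\partial_t)\gamma$. Hence
\[
|(\partial_s-\LL^*)\Gamma|\le C\frac{d^2}s\Gamma,\qquad D^2\log\Gamma=-\frac{\nabla^2d^2}{4s}-\frac{dt^2}{2bs}\ge-\Big(\frac1{2s}+C\frac{d^2}s\Big)\hat g .
\]
Since $\chi^2D^2\log\chi=\chi D^2\chi-d\chi\otimes d\chi$ and $|\nabla\Gamma|+b|\partial_t\Gamma|\le C\Gamma/s$, all terms containing derivatives of $\chi$ are bounded by $C\Gamma/s$. On their support, either $d\ge\frac38$ or $|t-t_0+as|\ge\frac14$, and in both cases $\Gamma/s\le C\tilde\gamma$. The bound $\int\beta\le C$ is clear. Where $d^2/s>4n|\log s|$ we have $(d^2/s)\Gamma\le Cs^{-n/2}e^{-d^2/8s}\tilde\gamma\le C\tilde\gamma$, which gives the last bound.

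(ii) If $b=1$, use $\tilde\gamma\le(8\pi s)^{-1/2}$. If $a=1$, then $\int_0^\infty\tilde\gamma\,ds=\min\{1,e^{-(t-t_0)/2b}\}$. (This is the exponential profile on which the time cut-off of \cite[Section 3]{Aud} is built.)

(iii) In normal coordinates the space factor is a Gaussian of width $\sqrt s$. The time factor is a Gaussian whose shift and width are at most $C\ell(\sqrt s)$.

(iv) Take $r_1^2\le s_0/2$. If $|t_0|\le ar_1^2$, set $s(z):=s_0+t_0/a$. The two time factors then have the same centre, and the ratio of their variances is $1+O(r_1^2/s_0)$. Otherwise $|t_0|\le r_1\sqrt b$, and we set $s(z):=s_0$. The time factors now differ by a shift of $O(r_1/\sqrt{s_0})$ standard deviations. In both cases the space factors differ by at most $C(n,s_0)r_1$.
\end{proof}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(w\,dx\,dt)$, and a dot for $s\,\partial_s$. Given a local minimizer $u$ in $\CC_1$ and $q\in\RR^N$, we define
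\[
\sE(z,s):=s\int e\,w,\qquad\sH_q(z,s):=\|u-q\|^2,\qquad V:=-s\,\partial_Zu,\qquad Z:=D\log w+a\partial_t .
\]

\begin{lem}\label{lem:mono}
For every $z\in\CC_{1/2}$ there is $f(s)\ge0$ such that
\begin{equation}\label{eq:mono}
\dot\sE\ge2\|V\|^2-f,\qquad\int_0^\sigma f\,\frac{ds}s\le C\sigma^{1/2}\theta(0,1)\quad\text{for }\sigma\le\tfrac18 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:Ebound}
\sup_{s\le1/8}\sE(z,s)+\int_0^{1/8}\|V\|^2\,\frac{ds}s\le C\theta(0,1),\qquad\big|\dot\sH_q-2\langle u-q,V\rangle\big|\le Cs\sup_{\CC_1}|u-q|^2 .
\end{equation}
\end{lem}

\begin{proof}
Take $Y:=wZ=Dw+aw\partial_t$ in \eqref{eq:inner}. Since $\dv Y=\LL^*w$,
\begin{align*}
\int e\,\LL^*w&=2\int S:D^2w+2aS(Dw,\partial_t)+a^2wS(\partial_t,\partial_t)\\
&=2\int_{\{w>0\}}w\,S:D^2\log w+w|\partial_Zu|^2 .
\end{align*}
As $S\ge0$ and $\operatorname{tr}S\le e$, Lemma \ref{lem:kernel}(i) gives $\dot\sE\ge2\|V\|^2-f$ with
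\[
f:=3s^2\int e\beta\le Cs|\log s|\,\sE+Cs^2\int e\tilde\gamma .
\]
By Lemma \ref{lem:kernel}(ii), $\int_0^{1/8}\int e\tilde\gamma\,ds\le\theta(0,1)$. To start the integration at $s=\frac18$, observe that these inequalities persist for $s\le\frac3{16}$, with the same proofs. Since $w\le C\tilde\gamma$ for $s\in[\frac18,\frac3{16}]$, we have $\sE\le C\theta(0,1)$ at some point of that interval. Gronwall's lemma, applied for decreasing $s$, bounds $\sE$ on $(0,\frac18]$. The bounds on $f$ and $V$ follow.

Finally, $s\int|u-q|^2\dv Y=2\langle u-q,V\rangle$, and the last inequality follows from $\int\beta\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:morrey}]
Let $z=(x,t)\in\CC_{1/4}$ and $r\le\frac1{16}$. If $|t''-t|<\ell(r)$, then
\[
\int_{|t'-t|<3\ell(r)}\gamma_{br^2}(t''-t'+ar^2)\,dt'\ge\int_{-\ell(r)}^{\ell(r)}\gamma_{br^2}\ge c>0 .
\]
Averaging $\sE((x,t'),r^2)$ over these $t'$, we obtain
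\begin{equation}\label{eq:thetaE}
\theta(z,r)\le C\sup_{z'\in\CC_{3r}(z)}\sE(z',r^2).
\end{equation}
By \eqref{eq:Ebound}, $\theta(0,r)\le C\theta(0,1)$ for $r\le\frac1{16}$, and the same is trivial for $\frac1{16}\le r\le1$. We conclude by applying this in $\CC_{R/2}(z')\subset\CC_R(z)$.
\end{proof}

We also need to know that an equicontinuous map with small energy has small oscillation.

\begin{lem}\label{lem:interp}
Given $K,\alpha,\eta>0$, there is $\delta=\delta(n,K,\alpha,\eta)>0$ with the following property. Let $u$ be a local minimizer in $\CC_{2r}(z)$ and let $\rho>0$. Assume that $\theta(z,2r)\le\delta\rho^2$ and
\[
\osc_{\CC_{\sigma r}(z')}u\le K\sigma^\alpha\rho\qquad\text{for }z'\in\CC_r(z),\ 0<\sigma\le\tfrac12 .
\]
Then $\omega(z,r)\le\eta\rho$.
\end{lem}

\begin{proof}
Normalize $\CC_{2r}(z)=\CC_1$. We claim that $\int\chi^2|\partial_tu|^2\le C\theta(0,1)$. This is obvious if $b=1$. If $a=1$, it follows from \eqref{eq:inner} with $Y=\chi^2\partial_t$, which gives $\int\chi^2|\partial_tu|^2\le C\int e+C\int\chi|\partial_tu||Du|$.

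By Poincar\'e's inequality on $B_{3/4}\times(-\frac34,\frac34)$, there is a constant vector $\bar u$ with $\int_{\CC_{3/4}}|u-\bar u|^2\le C\delta\rho^2$. Averaging over $\CC_{\sigma/2}(z')$, we find
\[
|u(z')-\bar u|\le K\sigma^\alpha\rho+C\sigma^{-(n+2)/2}\delta^{1/2}\rho\qquad\text{for }z'\in\CC_{1/2}.
\]
Also $\theta(0,\frac12)\le C\delta\rho^2$. It remains to choose first $\sigma$ and then $\delta$.
\end{proof}

\section{Uniform H\"older estimates}\label{sec:holder}
In this section $X$ is admissible and constants may depend on $n$ and $X$.

\begin{prop}\label{prop:holder}
There are $\alpha,\delta_1\in(0,1)$ and $C>0$ such that every local minimizer in $\CC_R(z)$ with $\theta(z,R)\le\delta_1$ satisfies $\osc_{\CC_r(z)}u\le C(r/R)^\alpha$ for $r\le R/2$.
\end{prop}

We will prove the following statement by downward induction on $k=m+1,\dots,0$.

\medskip
\noindent$(S_k)$\quad\emph{There are $\lambda_k,\alpha_k\in(0,\frac12]$ and $C_k>0$ such that, for every local minimizer in $\CC_R(z)$,}
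\[
\omega(z,R)\le\lambda_k\varrho_k(u(z))\quad\Longrightarrow\quad\omega(z,r)\le C_k(r/R)^{\alpha_k}\omega(z,R)\quad\text{\emph{for all }}r\le R.
\]

We use point selection in the following form.

\begin{lem}\label{lem:pick}
Let $\mathsf r:\CC_R\to(0,\infty)$ be locally bounded away from zero, with $\mathsf r(0)\le(R/10)^2$. Then there is $z_*$ such that $r:=\mathsf r(z_*)\le\mathsf r(0)$, $\CC_{\sqrt r}(z_*)\subset\CC_{R/2}$, and $\mathsf r\ge r/2$ in $\CC_{\sqrt r}(z_*)$.
\end{lem}

\begin{proof}
Start from $z_0=0$. As long as possible, choose $z_{i+1}$ with $\hat d(z_i,z_{i+1})<\mathsf r(z_i)^{1/2}$ and $\mathsf r(z_{i+1})<\mathsf r(z_i)/2$. Since $\sum_i\mathsf r(z_i)^{1/2}<4R/10$, all the cylinders involved lie in $\CC_{R/2}$. Hence the process stops.
\end{proof}

\begin{lem}[Oscillation decay]\label{lem:decay}
Let $0\le k\le m+1$ and, if $k\le m$, assume $(S_{k+1})$. There is $\tau\in(0,\frac14)$ such that for every $\alpha\in(0,1)$ there is $\lambda>0$ with the following property. If $u$ is a local minimizer in a normalized cylinder $\CC_1$ and $\Omega>0$ satisfies
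\begin{equation}\label{eq:hyp}
\omega(0,1)\le\Omega\le\lambda\varrho_k(u(0)),\qquad\osc_{\CC_r(z)}u\le\Omega r^\alpha\quad\text{for }z\in\CC_{1/2},\ r\le\tfrac12,
\end{equation}
then $\omega(0,\tau)\le\Omega/16$.
\end{lem}

\begin{proof}
We measure lengths in $\RR^N$ in units of $\Omega$, so that $\omega(0,1)\le1$. Let $h:=10^{-6}$. We will choose small constants $\delta,s_0,r_1,r_2,\tau$, in this order. They, and the constants $C$, are \emph{independent of $\alpha$}. The number $\lambda$ is chosen last.

\smallskip
\emph{Step 1: decay of the energy.} In the cases treated below we will have
\begin{equation}\label{eq:EV}
\sE(z,s)\le C(\|V\|+s)\qquad\text{for }z\in\CC_{1/2},\ s\le\tfrac18 .
\end{equation}
By \eqref{eq:Ebound}, this implies $\int_0^{1/8}\sE^2\,ds/s\le C$. So, for $s\le\frac1{64}$, there is $s'\in[s,\sqrt s]$ with $\sE(z,s')^2\le C/|\log s|$. By \eqref{eq:mono},
\begin{equation}\label{eq:logdecay}
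\sE(z,s)\le C|\log s|^{-1/2}.
\end{equation}
In view of \eqref{eq:thetaE}, $\theta(0,\tau)^{1/2}\le\frac1{32}$ for small $\tau$. Thus, once \eqref{eq:EV} is known, it suffices to show that $\osc_{\CC_\tau}u\le\frac1{32}$.

\smallskip
\emph{Step 2: the case $k=m+1$.} Take $\lambda\le\frac12$. Then $d_0:=\dist(u(0),X)\ge2$, and $d_0/2\le\dist(u,X)\le2d_0$ in $\CC_1$. From $\theta(0,1)\le1$ we get $\Lambda d_0^2\le C$. Hence $\Lambda\dist^2(u,X)+|\LL u|\le C$.

Let $v:=u-u(0)$. Multiplying $\LL u$ by $swv$ and integrating by parts gives $s\int w|Du|^2=\langle v,V\rangle+O(s)$, so \eqref{eq:EV} holds. By Lemma \ref{lem:kernel}(i), $|\partial_s\int vw|\le C$, and therefore $|v(z)-\int vw_{z,s}|\le Cs$. Lemma \ref{lem:kernel}(iv) with $\eta=h$ now yields $|v(z)-\int vw_{0,s_0}|\le Cs_0+h$ in $\CC_{r_1}$. This concludes the case, if $s_0$ is small.

\smallskip
\emph{Step 3: the case $k\le m$.} Let $\lambda':=\lambda_{k+1}$ and take $\lambda\le\lambda'$. If $\dist(u(0),X_k)\ge1/\lambda'$, then $(S_{k+1})$ applies in $\CC_1$ and we are done. Otherwise, set
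\[
A:=2+1/\lambda',\qquad K:=\{q\in X_k:|q-u(0)|\le A\}.
\]
The set $K$ contains every point of $X_k$ nearest to a value $u(z)$, $z\in\CC_1$. Also $|u-q|\le A+1$ in $\CC_1$ for $q\in K$.

For small $\lambda$, \eqref{eq:hyp} shows that $K\cap X_{k-1}=\emptyset$. It also shows that for $q\in K$ the field $\xi_q$ is defined on $B(q,1/\kappa)$, with
\begin{equation}\label{eq:kappa}
|\xi_q(y)-(y-q)|\le\kappa|y-q|^2,\qquad\kappa:=2\lambda/c_0 .
\end{equation}
We may assume $A\lambda\le1$. Then the truncation in the definition of $\varrho_{k+1}$ is inactive on $u(\CC_1)$, and the hypothesis of $(S_{k+1})$ reads $\omega(z,R)\le\lambda'\dist(u(z),X_k)$.

Taking $\eta=sw$ in \eqref{eq:outer}, we obtain
\begin{equation}\label{eq:ExiV}
\sE\le\langle\xi_q(u),V\rangle\qquad\text{for every }q\in K.
\end{equation}
In particular, \eqref{eq:EV} and \eqref{eq:logdecay} hold.

Let $s\le2s_0$. By Lemma \ref{lem:kernel}(iii), $w$ has mass at least $\frac14$ in $\CC_{s^{1/4}}(z)$ and at most $Cs^2$ outside. By \eqref{eq:hyp} and \eqref{eq:kappa}, it follows that
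\begin{gather}
\sup_{\CC_{s^{1/4}}(z)}|u-q|\le2\sH_q^{1/2}+s^{\alpha/4},\label{eq:sup}\\
\|\xi_q(u)\|\le\sH_q^{1/2}\big(1+2\kappa\sH_q^{1/2}+\kappa s^{\alpha/4}\big)+Cs .\label{eq:xinorm}
\end{gather}
Finally, we choose $r_1$ by Lemma \ref{lem:kernel}(iv) so that
\begin{equation}\label{eq:Hclose}
|\sH_q(z,s(z))-\sH_q(0,s_0)|\le h\qquad\text{for }z\in\CC_{r_1},\ q\in K.
\end{equation}

\smallskip
\emph{Step 4: first alternative.} Assume that $\sH_q(0,s_0)\le2h$ for some $q\in K$. By \eqref{eq:Ebound}, \eqref{eq:kappa} and \eqref{eq:ExiV}, we have $\dot\sH_q\ge-C\kappa\|V\|-Cs$. Fix $s_*<s_0/2$, depending on $\alpha$, with $s_*^{\alpha/4}\le\sqrt h$. For $z\in\CC_{r_1}$, \eqref{eq:Hclose}, \eqref{eq:Ebound} and the Cauchy--Schwarz inequality give
\[
\sH_q(z,s_*)\le3h+Cs_0+C\kappa|\log s_*|^{1/2}\le4h,
\]
if $s_0$ and then $\lambda$ are small. By \eqref{eq:sup}, $|u(z)-q|\le5\sqrt h$. Hence $\osc_{\CC_{r_1}}u\le\frac1{100}$, and we are done.

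\smallskip
\emph{Step 5: second alternative.} From now on $\sH_q(0,s_0)>2h$ for every $q\in K$. Let $\delta\le\frac1{100}$. We claim that
\begin{equation}\label{eq:freq}
\sE(z,s)\le4\delta\,\sH_q(z,s),\qquad\sH_q(z,s)\ge s^{1/4}\qquad\text{for }z\in\CC_{r_1},\ q\in K,\ 0<s\le s(z).
\end{equation}
Fix $z$ and $q$, write $\sH=\sH_q$, and let $\sN:=\sE/\sH$ be the frequency. At $s=s(z)$ we have $\sH\ge h$ and, by \eqref{eq:logdecay}, $\sN\le\delta$ if $s_0$ is small. Let $(s_1,s(z)]$ be the maximal interval on which \eqref{eq:freq} holds. On it we set
\[
\mathsf x:=\frac{\|V\|}{\sH^{1/2}},\qquad\mathsf y:=\frac{\langle u-q,V\rangle}{\sH},\qquad F:=\frac{f+s}{\sH},
\]
so that $|\mathsf y|\le\mathsf x$. Since $\sH\ge s^{1/4}$, a dyadic summation of \eqref{eq:mono} gives $\int_{s_1}^{s(z)}F\,ds/s\le Cs_0^{1/4}$. By Lemma \ref{lem:mono},
\begin{equation}\label{eq:Ndot}
|\dot\sH/\sH-2\mathsf y|\le CF,\qquad\dot\sN\ge2\mathsf x^2-2\sN\mathsf y-CF .
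\end{equation}
By \eqref{eq:ExiV} and \eqref{eq:xinorm},
\begin{equation}\label{eq:Nx}
\sN\le\mathsf x\,(1+2\kappa\sH^{1/2}+\vartheta),\qquad\vartheta:=\kappa s^{\alpha/4}+Cs\sH^{-1/2}\le\kappa s^{\alpha/4}+CF .
\end{equation}
Let $W:=\exp(4\kappa\sH^{1/2})$. For small $\lambda$ we have $1\le W\le2$, and so $2\kappa\sH^{1/2}<1$. From \eqref{eq:Ndot},
\[
W^{-1}s\,\partial_s(W\sN)\ge2\mathsf x^2-2\sN\mathsf y(1-2\kappa\sH^{1/2})-CF\ge2\mathsf x\big[\mathsf x-\sN(1-2\kappa\sH^{1/2})\big]-CF .
\]
If $\mathsf x\ge\sN$, the bracket is nonnegative. Otherwise $\mathsf x\le1$, and the bracket is at least $-\vartheta$ by \eqref{eq:Nx}. Hence $s\,\partial_s(W\sN)\ge-4\kappa s^{\alpha/4}-CF$, and integration gives
\begin{equation}\label{eq:N3}
\sN(s)\le2\delta+16\kappa/\alpha+Cs_0^{1/4}\le3\delta .
\end{equation}

Next, \eqref{eq:Ndot} implies $\dot\sN\ge\mathsf x^2-\sN^2-CF$. With $T:=\log(s(z)/s)$, it follows that
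\[
\int_s^{s(z)}\mathsf x^2\,\frac{ds'}{s'}\le\delta+16\delta^2T+Cs_0^{1/4}.
\]
Since $2\mathsf y\le\frac18+8\mathsf x^2$, we get $\log(\sH(s(z))/\sH(s))\le1+T/4$. Therefore
\begin{equation}\label{eq:H2}
\sH(s)\ge\tfrac h3\,(s/s(z))^{1/4}\ge2s^{1/4},
\end{equation}
if $s_0$ is small. The improved bounds \eqref{eq:N3} and \eqref{eq:H2} force $s_1=0$, which proves \eqref{eq:freq}.

\smallskip
\emph{Step 6: conclusion.} If $u(z)=q\in X_k$ for some $z\in\CC_{r_1}$, then $\sH_q(z,s)=O(s)$ because $u\in C^1$. This contradicts \eqref{eq:freq}. Thus $\rho(z):=\dist(u(z),X_k)>0$ in $\CC_{r_1}$. As $u\in C^1$, the function
\[
\mathsf r(z):=\sup\{r\le r_1:\ \omega(z,r')\le\lambda'\rho(z)\text{ for all }r'\le r\}
\]
is locally bounded away from zero in $\CC_{r_1}$. We claim that $\mathsf r(0)\ge r_2$ for a small constant $r_2$. Then $(S_{k+1})$ gives $\omega(0,\tau)\le C_{k+1}A(\tau/r_2)^{\alpha_{k+1}}$, which ends the proof.

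Suppose that $\mathsf r(0)<r_2\le(r_1/10)^2$. Let $z_*=(x_*,t_*)$ and $r$ be given by Lemma \ref{lem:pick}. Set $\rho:=\rho(z_*)$, and let $q\in K$ be nearest to $u(z_*)$. By continuity in the radius,
\begin{equation}\label{eq:touch}
\omega(z_*,r)=\lambda'\rho .
\end{equation}
For $z\in\CC_{\sqrt r}(z_*)$ we have $\osc_{\CC_{r/2}(z)}u\le\lambda'\rho(z)\le|u(z)-q|$. We move from $z_*$ by steps of length at most $r/4$ in space and $\ell(r)/16$ in time. Each step at most doubles $|u-q|$, so
\[
|u(x,t)-q|\le C\rho\exp\Big(C\frac{d(x,x_*)}r+C\frac{|t-t_*|}{\ell(r)}\Big)\qquad\text{in }\CC_{\sqrt r}(z_*).
\]
Outside this cylinder we use $|u-q|\le A+1$. Lemma \ref{lem:kernel}(iii) then gives $\sH_q(z,4r^2)\le C\rho^2+Cr^2$ for $z\in\CC_{6r}(z_*)$. By \eqref{eq:freq}, $\sH_q(z,4r^2)\ge r^{1/2}$, so the term $Cr^2$ can be absorbed if $r_2$ is small. Hence \eqref{eq:freq} and \eqref{eq:thetaE} yield
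\[
\theta(z_*,2r)\le C\delta\rho^2,
\]
with $C$ independent of $\delta$.

On the other hand, for $z\in\CC_r(z_*)$ we have $\rho(z)\le2\rho$, and $(S_{k+1})$ applies in $\CC_{r/2}(z)$. It gives $\osc_{\CC_{\sigma r}(z)}u\le2C_{k+1}\sigma^{\alpha_{k+1}}\rho$ for $\sigma\le\frac12$. If $\delta$ was chosen small enough, Lemma \ref{lem:interp} gives $\omega(z_*,r)\le\lambda'\rho/2$. This contradicts \eqref{eq:touch}.
\end{proof}

\begin{cor}\label{cor:Sk}
$(S_k)$ holds for $k=m+1,\dots,0$.
\end{cor}

\begin{proof}
By induction, Lemma \ref{lem:decay} is available for the index $k$. Choose $\alpha$ with $\tau^\alpha=\frac12$, and then $\lambda$. Normalize the cylinder and assume that $\omega_1:=\omega(0,1)\le\lambda_k\varrho_k(u(0))$.

For $z\in\CC_{1/2}$, let $L(z):=\frac12-\hat d(z,0)$. By Proposition \ref{prop:morrey}, $\omega(z,r)\le C\omega_1$ for $r\le L(z)$. Since $u\in C^1$, the number
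\[
\Xi:=\sup\big\{(L(z)/r)^\alpha\,\omega(z,r):\ z\in\CC_{1/2},\ 0<r\le L(z)\big\}
\]
is finite. It suffices to show that $\Xi\le C\omega_1$, so we assume $\Xi>0$. Choose $(z,r)$ for which the value is at least $\Xi/2$, and set $R:=r/\tau$.

Suppose that $R\le L(z)/2$. For $z'\in\CC_{R/2}(z)$ and $r'\le R$ we have $L(z')\ge L(z)/2\ge r'$, and so
\[
\omega(z',r')\le\Xi\,(2r'/L(z))^\alpha\le8\,\omega(z,r)\,(r'/R)^\alpha .
\]
For small $\lambda_k$, the number $\Omega:=8\omega(z,r)\le C\omega_1$ satisfies $\Omega\le\lambda\varrho_k(u(z))$. Lemma \ref{lem:decay} in $\CC_R(z)$ then gives $\omega(z,r)\le\omega(z,r)/2$, which is absurd. Hence $L(z)/r\le2/\tau$, and $\Xi\le C\omega_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holder}]
Normalize the cylinder, and recall that $\varrho_0\equiv1$. For $z\in\CC_{1/2}$, let $\mathsf r(z)$ be the largest $r\le\frac14$ such that $\omega(z,r')\le\lambda_0$ for all $r'\le r$.

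Suppose that $\mathsf r(0)\le\frac1{400}$, and take $z_*$ and $r$ from Lemma \ref{lem:pick}. Then $\omega(z_*,r)=\lambda_0$, while $\theta(z_*,2r)\le C\delta_1$ by Proposition \ref{prop:morrey}. Moreover, $(S_0)$ applies in $\CC_{r/2}(z)$ for every $z\in\CC_r(z_*)$. For small $\delta_1$, Lemma \ref{lem:interp} with $\rho=1$ gives $\omega(z_*,r)\le\lambda_0/2$, a contradiction.

Thus $\mathsf r(0)>\frac1{400}$, and $(S_0)$ gives $\omega(0,r)\le Cr^{\alpha_0}$ for $r\le\frac1{400}$. After decreasing $\delta_1$, the same argument applies in $\CC_{1/2}(z)$ for every $z\in\CC_{1/2}$. A covering gives the remaining radii.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:flow} and \ref{cor:Q}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_\vep$ be given by Proposition \ref{prop:global}. The bound on $\Theta$ follows from \eqref{eq:global}. The maps $u_{\vep,\Lambda}$ are local minimizers with $(a,b)=(1,\vep)$. For these parameters $\hat d(z,z')\le\|z-z'\|$, and $\CC_R(z_0)=\PP_R(z_0)$ because $\vep\le R^2$. By \eqref{eq:Lconv}, $\theta(z_0,R)\to\Theta$ as $\Lambda\to\infty$.

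If $\Theta<\delta_0$ and $\delta_0$ is small, then for large $\Lambda$ Proposition \ref{prop:holder} applies in $\CC_{R/2}(z)$ for every $z\in\PP_{R/4}(z_0)$. By a covering, $u_{\vep,\Lambda}$ satisfies \eqref{eq:main1}, and so does the limit $u_\vep$.

If $X$ is a cone, $c\,u_{\vep,\Lambda}$ is a local minimizer for every $c>0$. Applying the above whenever $c^2\Theta<\delta_0$, we obtain \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
By \eqref{eq:global}, along a sequence $\vep_j\to0$ the maps $u_j:=u_{\vep_j}$ converge weakly to some $u\in\UU_0(X)$. We may also assume that $e_{\vep_j}(u_j)\,dx\,dt\rightharpoonup\mu$, where $\mu(M\times J)\le E_0|J|$ for every interval $J$. Note that $\vep_j|\partial_tu_j|^2\to0$ in $L^1$. Averaging the second bound of \eqref{eq:global} in time, we get \eqref{eq:energy} for a.e.\ $t$. It extends to every $t$ by lower semicontinuity, since $u$ is continuous with values in $L^2(M)$.

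\smallskip
\emph{Step 1: the singular set.} If $X$ is a cone, let $U:=M_\infty$. Otherwise, let $U$ be the union of the cylinders $\PP_{R/4}(z)$ such that $\PP_R(z)$ is interior and $\mu(\overline{\PP_R(z)})<\delta_0R^n$. Set $\Sigma:=M_\infty\setminus U$. By Theorem \ref{thm:main}, $u_j\to u$ locally uniformly in $U$ and $u\in C^{\alpha,\alpha/2}_{loc}(U)$.

Every closed interior cylinder of radius $R$ centred on $\Sigma$ has $\mu$-measure at least $\delta_0R^n$. Taking maximal disjoint families, we see that for small $R$ a compact subset of $\Sigma$ is covered by $O(R^{-n})$ cylinders of radius $3R$. Likewise, a compact subset of $\Sigma_t$ is covered by at most $2\delta_0^{-1}E_0R^{2-n}$ balls of radius $3R$. This proves (ii) and (iii).

\smallskip
\emph{Step 2: strong convergence in $U$.} Write $\mu=|\nabla u|^2dx\,dt+\nu$, with $\nu\ge0$. Each $X_k\setminus X_{k-1}$ is a countable union of compact sets $K$. It is therefore enough to show that $\int_{u^{-1}(K)}\eta\,d\nu=0$ for such $K$ and for $0\le\eta\in C_0^\infty(U)$.

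For small $\sigma$, let $\{q_l\}$ be a maximal $\sigma$-separated subset of $K$. Choose smooth $\chi_l:\RR^N\to[0,1]$, equal to $1$ on $B(q_l,\sigma)$, supported in $B(q_l,2\sigma)$, and with $|\nabla\chi_l|\le C/\sigma$. Their supports have bounded overlap, and $\sum_l\chi_l\ge1$ on $K$.

Set $\eta_l:=\eta\chi_l(u)$. For large $j$ we have $|u_j-q_l|<3\sigma$ on $\supp\eta_l$. We apply \eqref{eq:constr} to $u_j$, with test function $\eta_l$ and with $\zeta$ a cut-off of $-\xi_{q_l}$. By \eqref{eq:xi},
\[
\int\eta_l|\nabla u_j|^2\le-\int\xi_{q_l}(u_j)\cdot\big(\partial_{\nabla\eta_l}u_j+(\eta_l+\vep_j\partial_t\eta_l)\,\partial_tu_j\big).
\]
The right-hand side passes to the limit, by uniform and weak convergence. We sum over $l$ and use that $\xi_{q_l}(u)=u-q_l+O(\sigma^2)$ on $\supp\eta_l$. This gives
\[
\int_{u^{-1}(K)}\eta\,d\nu+\int\eta\,\nabla u:\nabla\big(\phi_\sigma(u)\big)\le C\sigma,\qquad\phi_\sigma(y):=\sum_l\chi_l(y)(y-q_l),
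\]
with $C$ independent of $\sigma$. The maps $\phi_\sigma$ are uniformly Lipschitz and $|\phi_\sigma|\le C\sigma$. Hence $\nabla(\phi_\sigma(u))\rightharpoonup0$ in $L^2_{loc}$ as $\sigma\to0$. We conclude that $\nu=0$ in $U$, that is, $\nabla u_j\to\nabla u$ in $L^2_{loc}(U)$.

\smallskip
\emph{Step 3: the equations.} We can now pass to the limit in Lemma \ref{lem:constr}, for test objects supported in $U$. Fields $Y$ tangent to $M$ give \eqref{eq:stat}. The choice $Y=\eta\partial_t$ gives \eqref{eq:locen}, by lower semicontinuity. Since $\zeta(u_j)\rightharpoonup\zeta(u)$ in $H^1_{loc}$, \eqref{eq:constr} gives \eqref{eq:weak} for Lipschitz $\eta\ge0$ supported in $U$.

For general $\eta$, the covering of Step 1 provides Lipschitz functions $0\le\varphi_R\le1$ with $|\nabla\varphi_R|\le C/R$, which vanish near $\Sigma\cap\supp\eta$ and equal $1$ outside a set $G_R$ of measure $O(R^2)$. We test with $\eta\varphi_R$. The additional term is bounded by $C\|\nabla u\|_{L^2(G_R)}$, which tends to zero with $R$. This proves \eqref{eq:weak}.
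\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
We identify $\AQ(\RR^p)$ with an admissible cone $X$ as in Appendix \ref{app}. This preserves all products $\partial_Yu\cdot\partial_{Y'}u$. Corollary \ref{cor:flow} then gives every assertion except \eqref{eq:Qouter} and the last one.

By linearity and density, it suffices to prove \eqref{eq:Qouter} for test fields $\eta(z)\psi(y)$, with $\eta\ge0$ and $\psi\in C_0^\infty(\RR^p;\RR^p)$. Write $v=\sum_i\pt{v_i}$ for $u_{\vep_j}$. The competitors $\sum_i\pt{v_i+he^{t/\vep_j}\eta\psi(v_i)}$, $h\in\RR$, together with \eqref{eq:global}, give
\begin{equation}\label{eq:Qeps}
\int\sum_i\psi(v_i)\cdot\partial_Yv_i+\int\eta\sum_i\nabla v_i:\big(\psi'(v_i)\nabla v_i\big)=O(\vep_j),\qquad Y:=\nabla\eta+\eta\partial_t .
\end{equation}
On $\supp\eta$, the maps $v$ converge uniformly to $u$ and take values in a fixed compact set.

Consider the first integral, and fix $\sigma>0$. Given $T\in\AQ$, choose $\phi\in C_0^\infty(\RR^p)$ with $\nabla\phi=\psi$ on the support of $T$. Then $|\psi-\nabla\phi|\le\sigma$ on the support of every $T'$ close to $T$. A finite partition of unity $\{\chi_l\}$ on the compact set therefore gives
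\[
\sum_i\psi(v_i)\cdot\partial_Yv_i=\sum_l\chi_l(v)\,\partial_Y\Big(\sum_i\phi_l(v_i)\Big)+O(\sigma)|\partial_Yv|,
\]
and the same identity holds for $u$. The sum over $l$ converges weakly in $L^2$. As $\sigma$ is arbitrary, the first integral in \eqref{eq:Qeps} converges to its value at $u$.

For the second integral, consider the Riemannian metrics $c\,\mathrm{Id}\pm\operatorname{sym}\psi'$ on $\RR^p$, with $c$ large. By Nash's theorem they are induced by smooth maps $\Phi_\pm$ into a Euclidean space. The two energies $\int\eta\sum_i|\nabla(\Phi_\pm(v_i))|^2$ are lower semicontinuous along our sequence. Their sum $2c\int\eta|\nabla v|^2$ converges to its value at $u$, by Corollary \ref{cor:flow}(i). Hence each of them does, and so does their difference. This proves \eqref{eq:Qouter}.

Finally, the cardinality of the support of $u(z)$ is bounded and lower semicontinuous in $z$. It is thus locally constant on a dense open set. There $u$ splits locally into continuous Sobolev sheets which either coincide or stay apart. By \eqref{eq:Qouter}, each sheet solves the heat equation.
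\end{proof}

\appendix
\section{}\label{app}
We verify Definition \ref{def:adm} for the examples in the introduction.

\smallskip
\emph{Polyhedra.} Let $X=K_0\cup\dots\cup K_m$, where the $K_i$ are closed convex polyhedra. Let $X_k$ be the set of points lying in at least $m+1-k$ of them. Given $q\in X_k\setminus X_{k-1}$, let $K$ be the intersection of those $K_i$ which contain $q$. If $q\notin K_i$, then $K\cap K_i\subset X_{k-1}$.

If $K\cap K_i$ is empty, the two polyhedra are at positive distance. Otherwise, Hoffman's bound \cite{Hof} gives $\dist(y,K\cap K_i)\le C(\dist(y,K)+\dist(y,K_i))$ for all $y$. In both cases $\dist(q,K_i)\ge c_0\varrho_k(q)$, with $c_0$ independent of $q$. So every $K_i$ which meets $B(q,c_0\varrho_k(q))$ contains $q$, and we can take $\xi_q(y)=y-q$.

\smallskip
\emph{Curved sets.} Suppose that a local diffeomorphism $\Psi$ of $\RR^N$ maps $X$, near $q$, onto a set which is star-shaped about $\Psi(q)$. Let $\xi(y):=\Psi'(y)^{-1}(\Psi(y)-\Psi(q))$. Then $-\xi$ is inward and $\xi'(y)=\mathrm{Id}+O(|y-q|)$. For $C$ large, $\xi_q(y):=(1+C|y-q|)\,\xi(y)$ has the required properties on a smaller ball, with constants controlled by the $C^2$ norms of $\Psi$ and $\Psi^{-1}$.

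This covers diffeomorphic images of compact polyhedra and, with $m=0$, compact submanifolds with boundary or corners. For the cone over a closed submanifold of the sphere, take $m=1$, $X_0=\{0\}$ and $\xi_0(y)=y$. Use the above fields when $|q|=1$, and set $\xi_q(y):=|q|\,\xi_{q/|q|}(y/|q|)$ for the other points.

\smallskip
\emph{Almgren's space.} We use White's version of Almgren's embedding \cite[Theorem 2.1 and Corollary 2.2]{DS}. It is a bi-Lipschitz embedding $\iota:\AQ(\RR^p)\to\RR^N$ such that, for each $T$, $|\iota(T)-\iota(T')|$ equals the distance between $T$ and $T'$ whenever $T'$ is close enough to $T$. Consequently $|\partial_Y(\iota\circ u)|^2=\sum_i|\partial_Yu_i|^2$ a.e.\ for Sobolev maps $u$, and mixed products are preserved by polarization.

Up to a constant factor, $\iota(T)$ lists in increasing order the projections of the points of $T$ on each of finitely many lines. It is thus induced by a positively homogeneous piecewise linear map on $(\RR^p)^Q$. Its image is a finite union of closed convex polyhedral cones, hence an admissible cone.

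\begin{thebibliography}{99}
\bibitem{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{Aud} A. Audrito, \emph{On the existence and H\"older regularity of solutions to some nonlinear Cauchy--Neumann problems}, J. Evol. Equ. 23 (2023).
\bibitem{Bre} H. Brezis, \emph{On a characterization of flow-invariant sets}, Comm. Pure Appl. Math. 23 (1970).
\bibitem{CL} L. Caffarelli, F.-H. Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. 21 (2008).
\bibitem{CS} Y. Chen, M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989).
\bibitem{DS} C. De Lellis, E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{GS} M. Gromov, R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
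\bibitem{HZZ} B.-X. Han, H.-C. Zhang, X.-P. Zhu, \emph{Lipschitz regularity of harmonic map heat flows from RCD spaces into CAT(0) spaces}, arXiv:2608.03442.
\bibitem{HS} J. Hirsch, L. Spolaor, \emph{Interior regularity for two-dimensional stationary $Q$-valued maps}, arXiv:2211.09052.
\bibitem{Hof} A. J. Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Res. Nat. Bur. Standards 49 (1952).
\bibitem{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{Dir} \emph{Interior regularity for Dir-stationary multi-valued maps}, preprint, arXiv:2612.14962.
\bibitem{LinCC} C.-C. Lin, \emph{Interior continuity of two-dimensional weakly stationary-harmonic multiple-valued functions}, arXiv:1108.0233.
\bibitem{Lin} F.-H. Lin, \emph{On nematic liquid crystals with variable degree of orientation}, Comm. Pure Appl. Math. 44 (1991).
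\bibitem{LSSW} F.-H. Lin, A. Segatti, Y. Sire, C. Wang, \emph{Heat flow of harmonic maps into CAT(0)-spaces}, arXiv:2601.18046.
\bibitem{LW} F.-H. Lin, C. Wang, \emph{Remarks on the heat flow of harmonic maps into CAT(0)-spaces}, arXiv:2603.10411.
\bibitem{May} U. F. Mayer, \emph{Gradient flows on nonpositively curved metric spaces and harmonic maps}, Comm. Anal. Geom. 6 (1998).
\bibitem{Min} B. Minemyer, \emph{Isometric embeddings of polyhedra into Euclidean space}, J. Topol. Anal. 7 (2015).
\bibitem{NTTV} B. Noris, H. Tavares, S. Terracini, G. Verzini, \emph{Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition}, Comm. Pure Appl. Math. 63 (2010).
\bibitem{Poo} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).
\bibitem{RSSS} R. Rossi, G. Savar\'e, A. Segatti, U. Stefanelli, \emph{Weighted Energy-Dissipation principle for gradient flows in metric spaces}, J. Math. Pures Appl. 127 (2019).
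\bibitem{Sch} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in: Seminar on nonlinear partial differential equations, Springer, 1984.
\bibitem{ST} E. Serra, P. Tilli, \emph{Nonlinear wave equations as limits of convex minimization problems: proof of a conjecture by De Giorgi}, Ann. of Math. 175 (2012).
\bibitem{Str} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988).
\bibitem{ZZ} H.-C. Zhang, X.-P. Zhu, \emph{Lipschitz regularity of harmonic map heat flows into CAT(0) spaces}, arXiv:2601.20579.
\bibitem{Zhu} W. Zhu, \emph{An energy reducing flow for multiple-valued functions}, preprint, 2006.
\end{thebibliography}

\end{document}
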